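\documentclass[11pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BL}{\mathbb{L}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\Coh}{\mathrm{Coh}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\PT}{\mathsf{PT}}
\newcommand{\DT}{\mathsf{DT}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\sP}{\mathsf{P}}
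\newcommand{\sN}{\mathsf{N}}
\newcommand{\sM}{\mathsf{M}}

\begin{document}
\title[The elliptic transformation law for genus one fibrations]{The elliptic transformation law for genus one fibered Calabi--Yau threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a Calabi--Yau threefold with an equidimensional genus one fibration. We show that over every curve class in the base, the Pandharipande--Thomas series of $X$ obeys the elliptic transformation law of Jacobi forms, both in the genus variable and in all K\"ahler variables of the fiber. The fibration need not have a section, its fibers may be reducible or multiple, and its base may be singular. Every genus one fibration of a Calabi--Yau threefold takes this form after flops.

The denominators of the series are products of theta functions. If only finitely many fibers are non-integral, they can be taken to be those predicted by Huang, Katz and Klemm.
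\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}
\subsection{Overview}
If a Calabi--Yau threefold is fibered in curves of genus one, its curve counts over a fixed class in the base are expected to form a meromorphic Jacobi form. Huang, Katz and Klemm \cite{HKK} made this prediction for Weierstrass fibrations. It has since been extended to fibrations with reducible fibers, with several sections, or with no section \cite{Sc, CKS}. The elliptic variables are then the genus parameter and the K\"ahler parameters of the fiber components.

Oberdieck and Shen \cite{OS} proved the elliptic transformation law in the genus parameter under three hypotheses: the fibration has a section, it has integral fibers over a non-singular base, and the class in the base is reduced. Laws in the K\"ahler parameters are known for special threefolds \cite{OP, Ban}. For fibrations without a section, Pioline and Schimannek \cite[Sec.~5.1]{PS} gave a heuristic derivation which assumes that there is no wall-crossing.

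We remove all three hypotheses of \cite{OS} and prove the law in all elliptic variables at once. We do not prove the modular transformation law, and our statements concern formal series.

\subsection{Genus one fibrations}
Throughout, $X$ is a non-singular complex projective threefold with $\omega_X \simeq \CO_X$ and $H^1(X,\CO_X)=0$, and
\[ \pi : X \to S \]
is a surjective morphism to a normal projective surface whose fibers are connected and of dimension one. The general fiber has genus one by adjunction. We denote its class by $F$.

The condition on the fiber dimension can always be achieved by flopping $X$ and modifying $S$ (Proposition~\ref{prop:flop}). The effect of a flop on curve counts is known \cite{Ca}.

\subsection{Stable pairs}
Let $N_1(X)$ and $N^1(X)$ be the lattices of curves and divisors modulo numerical equivalence. For $\beta \in N_1(X)$, let $P_n(X,\beta)$ be the moduli space of stable pairs of class $\beta$ and Euler characteristic $n$ \cite{PT}. Let $\sP_{n,\beta}$ be its Euler characteristic weighted by the Behrend function. For $H \in \pi_* N_1(X)$ put
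\[ \PT_H = \sum_{\pi_*\beta = H} \sum_{n \in \BZ} \sP_{n,\beta}\, q^n Q^{\beta}, \qquad \sZ_H = \frac{\PT_H}{\PT_0}, \qquad t = Q^F . \]
The surface $S$ has quotient singularities (Section~\ref{sec:base}), so we may define
\[ m = \tfrac12 H \cdot (H + K_S). \]

\subsection{Formal theta functions}
Let $\Gamma = \BZ \oplus N_1(X)$, and let $\Gamma_H$ be the set of $(n,\beta) \in \Gamma$ with $\pi_*\beta = H$. An element $\xi = (s,\omega) \in \BR \oplus N^1(X)_{\BR}$ defines the linear form $\xi(n,\beta) = sn + \omega\cdot\beta$. Let $R_\xi$ be the ring of formal sums $\sum a_{n,\beta} q^n Q^\beta$ with $a_{n,\beta}\in\BQ$ which have only finitely many terms in each half space $\xi \leq c$.

We call a series \emph{entire} if it lies in $R_{(s,\omega)}$ whenever $\omega\cdot F = 1$. This is the formal counterpart of being holomorphic in all elliptic variables. Entire series form an integral domain. The basic example is
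\[ \phi(z) = (2 - z - z^{-1}) \prod_{k \geq 1} \frac{(1-zt^k)^2(1-z^{-1}t^k)^2}{(1-t^k)^4}, \qquad z = \pm q^n Q^\beta, \]
which satisfies $\phi(t^k z) = t^{-k^2} z^{-2k}\phi(z)$. In the notation of \cite{OS}, $\phi(-q)$ is the weak Jacobi form $\phi_{-2,1}$. A \emph{theta product} is a finite product of series $\phi(\pm q^nQ^\beta)$ with $(n,\beta) \in \Gamma_0$ not proportional to $(0,F)$.

\subsection{Elliptic transformation law}
Let $\Lambda = \{ L \in N^1(X) : L\cdot F = 0\}$. The lattice $\BZ\oplus\Lambda$ acts on formal series by the substitutions
\[ \sigma_{k,L} : \quad q \mapsto q t^k, \qquad Q^\beta \mapsto Q^\beta t^{L\cdot\beta}. \]
They preserve entire series. Our main result is the following.

\begin{thm} \label{thm:main}
For every $H$ there is a theta product $\Theta_H$ such that $\Theta_H \sZ_H$ is entire. In the field of fractions of the ring of entire series,
\[ \sigma_{k,L}\, \sZ_H \ = \ q^{-2mk}\, t^{-mk^2} \cdot Q^{L\cdot\pi^*H}\, t^{\frac12 L^2\cdot\pi^*H} \cdot \sZ_H \]
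for all $k \in \BZ$ and $L \in \Lambda$.
\end{thm}

The product $\Theta_H\sZ_H$ is taken in $R_{(\varepsilon,h)}$, where $h$ is ample with $h\cdot F=1$ and $\varepsilon>0$ is small. We will see that this ring contains $\sZ_H$. We denote the monomial in front of $\sZ_H$ by $j_H(k,L)$. It is the factor of automorphy of a Jacobi form whose index is the quadratic form $mk^2 - \frac12 L^2\cdot\pi^*H$.

\subsection{Poles}
Every class $\beta$ in our $\Theta_H$ is the intersection of a vertical divisor with a divisor pulled back from $S$. So the components of isolated reducible fibers create no poles. When there are no other reducible fibers, we obtain an explicit denominator.

For a non-zero effective class $C$ on $S$, let $\dv(C)$ be the greatest common divisor of its degrees on Cartier divisors. For $e \geq 1$, let $l_e(H)$ be the largest possible number of summands with $e \mid \dv(H_i)$ in a decomposition $H = \sum H_i$ into non-zero effective classes. Define entire series $\Psi_e$ by
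\[ \phi(p^k) = \prod_{e \mid k} \Psi_e, \qquad p = -q. \]

\begin{thm} \label{thm:poles}
If all but finitely many fibers of $\pi$ are integral, then the conclusions of Theorem~\ref{thm:main} hold with
\[ \Theta_H = \prod_{e \geq 1} \Psi_e^{\, l_e(H)} . \]
\end{thm}

This is the least common denominator in the Huang--Katz--Klemm conjecture, as it is formulated in \cite[Conj.~A]{OSc}. For curves of degree $d$ in $S = \BP^2$ it is $\prod_{k=1}^d \phi(p^k)$.

For reduced $H$ only $\Psi_1$ occurs, and we recover the identity of power series in \cite[Thm~1]{OS}, with classes taken modulo torsion (Section~\ref{sec:reduced}). For non-reduced $H$ that identity is false in general (Section~\ref{sec:example}), so denominators must be cleared.

\subsection{Gromov--Witten theory}
Let $\phi_{0,1} = 10 - q - q^{-1} + O(t)$ be the weak Jacobi form of weight $0$ and index $1$ \cite{EZ}.

\begin{cor} \label{cor:GW}
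In the situation of Theorem~\ref{thm:poles}, let $S$ be non-singular and let $g_H$ be the sum of $m$ and the index of $\Theta_H$. Then
\[ \sZ_H = \frac{1}{\Theta_H} \sum_{i=0}^{g_H} f_i(Q)\, \phi_{-2,1}^{\,i}\, \phi_{0,1}^{\,g_H-i} \]
for series $f_i$ independent of $q$. They are determined by the Gromov--Witten invariants of $X$ of genus at most $g_H$.
\end{cor}

\subsection{Euler characteristics}
The argument works equally well without the Behrend function.

\begin{thm} \label{thm:euler}
Theorems~\ref{thm:main} and~\ref{thm:poles} remain true if $\sP_{n,\beta}$ is replaced by the topological Euler characteristic of $P_n(X,\beta)$, and $p=-q$ by $p=q$.
\end{thm}

Unweighted series need not be modular, as an example with an abelian threefold in \cite{OS} shows. We therefore expect that the modular law requires a different method.

\subsection{Idea of the proof}
Following \cite{OS}, we combine a derived equivalence with wall-crossing. The equivalence is the twist $T$ along $\pi^*$, which needs no section. It takes ideal sheaves to rank one sheaves with vertical torsion, and we return to ideal sheaves by wall-crossing inside $\Coh(X)$.

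Sheaves supported on fibers contribute a factor which cancels in $\sZ_H$, as in \cite{OS}. The new walls come from sheaves on vertical surfaces. We show that crossing such a wall only re-expands the generating series across a pole. This view of wall-crossing, and the notion of pair that we use, are due to Beentjes, Calabrese and Rennemo \cite{BCR}, who build on \cite{Br1, T2}. Buelles and Moreira \cite{BM} applied it to spherical twists along ruled surfaces. Fiberwise stability of vertical sheaves on Weierstrass models was studied by Diaconescu \cite{Di}.

The main work is to prove enough boundedness. It rests on a Bogomolov inequality for fiberwise semistable sheaves on arbitrary vertical divisors. The laws in the K\"ahler variables come from running the same argument for ideal sheaves twisted by $L \in \Lambda$.

\subsection{Plan of the paper}
Section~\ref{sec:geom} treats the geometry of $\pi$, and Section~\ref{sec:T} the functor $T$. Section~\ref{sec:pairs} sets up the wall-crossing formula, and Section~\ref{sec:bound} verifies its hypotheses. The theorems are proved in Section~\ref{sec:proofs}. Section~\ref{sec:appl} contains the proof of Corollary~\ref{cor:GW} and the example.

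\subsection{Conventions}
Classes of sheaves are numerical Chern characters. The functors $\pi_*$ and $\pi^*$ on complexes are derived. The letter $c$ denotes constants which may change from line to line. For a class $\CF$ of sheaves, ${}^\perp\CF$ is the class of sheaves with no non-zero map to an object of $\CF$.

If two series lie in a common ring $R_\xi$, each coefficient of their product is a finite sum, so the product does not depend on $\xi$. We use this without further comment.

\section{Genus one fibered Calabi--Yau threefolds} \label{sec:geom}
\subsection{Equidimensional models}
The following is known, compare \cite[Appendix~A]{Na}. It only serves to explain the scope of our results.

\begin{prop} \label{prop:flop}
Let $X \to S$ be surjective with connected fibers, not necessarily of dimension one. There are a sequence of flops $X \dashrightarrow X'$ and a birational morphism $S' \to S$ of normal projective surfaces, such that $X'$ is non-singular and projective and $X' \to S'$ is a morphism with one-dimensional fibers.
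\end{prop}
\begin{proof}
Suppose the fiber over $o \in S$ contains a divisor. Pull back a linear system of sufficiently ample curves through $o$ and write it as $E + |M|$, where $E \neq 0$ is the fixed part. Run the minimal model program for $(X,\varepsilon M)$ over $S$. Each step is a flop because $M$ is movable, and flops preserve smoothness \cite{Ko2}.

On the resulting model $X_1$ the transform of $M$ is semiample over $S$ \cite{KMM}. It defines $X_1 \to S_1 \to S$ with $S_1 \to S$ birational. This map is not an isomorphism, since the transform of $E$ has negative square on a general ample surface and so is not numerically trivial over $S$. Thus the Picard number of the base has increased. It is bounded by that of $X$, so the process stops.
\end{proof}

\subsection{The base} \label{sec:base}
A smooth surface germ in $X$ which meets a fiber in an isolated point is finite over $S$. Hence $S$ has quotient singularities \cite[Satz~2.8]{Bk}. Let $\CS$ be the smooth Deligne--Mumford stack with coarse space $S$ which agrees with $S$ over the smooth locus.

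For a local chart $U \to U/G \subset S$, the normalization of $X \times_S U$ is \'etale over $X$ in codimension one. By purity it is a $G$-torsor. So $\pi$ lifts to a morphism $X \to \CS$, which we also call $\pi$. It is flat, because source and target are smooth and the fibers are curves. Its geometric fibers are Gorenstein with trivial dualizing sheaf. Since $\omega_X \simeq \CO_X$, Koll\'ar's theorem \cite[Prop.~7.6]{Ko1}, applied on charts, gives an exact triangle
\begin{equation} \label{eq:kollar}
\CO_{\CS} \to \pi_*\CO_X \to \omega_{\CS}[-1].
\end{equation}

\subsection{Vertical sheaves}
A sheaf on $X$ is \emph{vertical} if its support does not dominate $S$. It is a \emph{fiber sheaf} if it is supported on finitely many fibers.

Fix an ample $\BQ$-divisor $h$ on $X$ with $h\cdot F = 1$. Fix also an ample divisor $A$ on $S$ which is twice a Cartier divisor, and write $A$ for its pullback too. We use the additive functions
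\[ r = \ch_1\cdot h\cdot A, \qquad \rho = -\ch_2\cdot A, \qquad d = \ch_2\cdot h, \]
the Euler characteristic $\chi$, and for $s \geq 0$ the combinations
\[ \kappa_s = r - s\rho, \qquad \ell_s = d + s\chi. \]
The function $\rho$ is integer valued, and $r,d$ take values in $\frac1N\BZ$ for a fixed $N$.

A vertical sheaf has $r \geq 0$, with equality exactly if its dimension is at most one. In that case $\rho \leq 0$, with equality exactly for fiber sheaves. All but finitely many vertical prime divisors are of the form $\pi^*C$, and then $r = A\cdot C$. So vertical sheaves with bounded $r$ have only finitely many first Chern classes.

For $L \in \Lambda$ we have $L\cdot A^2 = A^3 = 0$, and the Hodge index theorem gives
\begin{equation} \label{eq:hodge}
\rho(L) = -\tfrac12 L^2\cdot A \geq 0 .
\end{equation}
If $Y \subset X$ is a vertical subscheme with divisorial part $D$, then
\begin{equation} \label{eq:rho}
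\rho(L\otimes I_Y) \geq \rho(L(-D)) \geq 0.
\end{equation}
The first inequality is an equality exactly if $Y = D$ away from finitely many fibers.

\subsection{Subschemes of fibers}
Define $\DT_H$ like $\PT_H$, with Hilbert schemes in place of spaces of stable pairs. The DT/PT correspondence \cite{Br1} gives $\sZ_H = \DT_H/\DT_0$.

\begin{lemma} \label{lem:unit}
Let $\xi = (s,\omega)$ with $\omega\cdot F = 1$. Suppose that $s$ is sufficiently large, or that $\omega = h$ and $s>0$. Then $\DT_0 \in R_\xi$, and $\xi > 0$ on all terms of $\DT_0 - 1$. In particular $\DT_0$ is a unit in the intersection of any two such rings.
\end{lemma}
\begin{proof}
It suffices to show, for a subscheme $Z$ supported on a fiber, that
\[ \chi(\CO_Z) \geq 0 \quad\text{and}\quad |(\omega-h)\cdot [Z]| \leq c\,\chi(\CO_Z). \]
Pulling back to a chart of $\CS$ multiplies both quantities by the order of the stabilizer. So we may assume that $Z$ is supported on a geometric fiber $Y$ over a chart. Filtering by ideals of the base, we see that $\CO_Z$ is an iterated extension of sheaves $\CO_{Z_i}$ with $\emptyset \neq Z_i \subset Y$.

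If $Z_i = Y$, both quantities vanish. By \eqref{eq:kollar} and base change, $h^0(\CO_Y) = h^1(\CO_Y) = 1$. So if $Z_i \neq Y$, then $H^1(\CO_{Z_i})^\vee = \Hom(\CO_{Z_i},\CO_Y) = 0$ and $\chi(\CO_{Z_i}) \geq 1$. The classes $[Z_i]$ have $h$-degree at most one, so they lie in a finite set.
\end{proof}

\section{The derived equivalence $T$} \label{sec:T}
\subsection{Definition}
Consider $\pi^* : D^b(\CS) \to D^b(X)$. By \eqref{eq:kollar} the cone of $\mathrm{id} \to \pi_*\pi^*$ is the equivalence $-\otimes\omega_{\CS}[-1]$. It carries the left adjoint $\pi_! = \pi_*(-)\otimes\omega_{\CS}^{-1}[1]$ to the right adjoint $\pi_*$. These two properties imply that $\pi^*$ is spherical \cite{AL, Me}. Hence
\[ T = \operatorname{Cone}(\pi^*\pi_* \to \mathrm{id}) \]
is an autoequivalence of $D^b(X)$, with inverse $\operatorname{Cone}(\mathrm{id} \to \pi^*\pi_!)[-1]$. Both functors are local over $S$, and $T\pi^*(-) = \pi^*(-\otimes\omega_{\CS})$. On the generic fiber $T$ fixes every line bundle of degree zero.

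\subsection{Action on Chern characters}
For $L \in \Lambda$ put
\[ v_L(n,\beta) = e^L\cdot(1,0,-\beta,-n). \]
These are all the classes of rank one with $c_1 = L$.

\begin{lemma} \label{lem:num}
There is a Weil divisor $M$ on $S$, depending only on $L$ and $H$, such that for all $(n,\beta) \in \Gamma_H$ we have $e^{-\pi^*M}\, T v_L(n,\beta) = v_L(n',\beta')$ with
\[ q^{n'}Q^{\beta'} = c_L\cdot j_H(-1,-L)^{-1}\cdot \sigma_{-1,-L}(q^nQ^\beta). \]
Here $c_L$ is a monomial with exponent in $\Gamma_0$ which depends only on $L$.
\end{lemma}
\begin{proof}
Let $b = \pi_*(L^2)$, and let dots denote terms which depend only on $L$. By Grothendieck--Riemann--Roch and \eqref{eq:kollar}, the class $\pi_* v_L(n,\beta)$ has Chern character $(0,-M,-a)$, where
\[ M = H + K_S - \tfrac12 b, \qquad a = n + L\cdot\beta + \tfrac12 H\cdot K_S + \cdots . \]
Hence
\[ e^{-L}\, T v_L(n,\beta) = \big(1,\ \pi^*M,\ -\beta - L\cdot\pi^*M + aF,\ -n + \tfrac12 b\cdot M\big). \]
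Multiplying by $e^{-\pi^*M}$ gives
\begin{align*}
n' &= n - (H + \tfrac12 b)\cdot M = n - 2m + \cdots, \\
\beta' &= \beta + L\cdot\pi^*M - (a - \tfrac12 M^2)F \\
&= \beta - (n + L\cdot\beta)F + L\cdot\pi^*H + (m - \tfrac12 b\cdot H)F + \cdots . \qedhere
\end{align*}
\end{proof}

The monomials $j_H$ form a cocycle, and the elements $(-1,-L)$ generate $\BZ\oplus\Lambda$. So the lemma also shows that their exponents lie in $\Gamma$.

For a vertical class $w$ we have $c_1(Tw) = c_1(w) - \pi^*\pi_*\ch_2(w)$ and $\rho(Tw) = \rho(w)$. For the class of a fiber sheaf, $Tw = w - \chi(w)\,(0,0,F,0)$. In these two cases respectively,
\begin{equation} \label{eq:Tk}
r(T^{-k}w) = \kappa_k(w), \qquad d(T^{-k}w) = \ell_k(w).
\end{equation}

\subsection{Tilts}
Let $k \geq 1$ and let $E$ be a sheaf. The cone of $E \to T^kE$ is an iterated extension of the objects $\pi^*(\pi_*E\otimes\omega_{\CS}^{j})[1]$. Since $\pi$ is flat of relative dimension one, $T^kE$ lies in degrees $-1$ and $0$. Therefore $T^k\Coh(X)$ is a tilt of $\Coh(X)$ \cite[Lem.~1.1.2]{Po}, at the torsion pair
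\[ \CT^{(k)} = \{ G : T^{-k}G \text{ is a sheaf}\,\}, \qquad \CF^{(k)} = \{ G : T^{-k}G[1] \text{ is a sheaf}\,\}. \]
If a sheaf restricts to a line bundle of degree zero on the generic fiber, its maximal quotient in $\CF^{(k)}$ is vertical.

\begin{lemma} \label{lem:tilt}
Let $G$ be a non-zero vertical sheaf.
\begin{enumerate}
\item If $G \in \CT^{(k)}$, then $\kappa_k(G) > 0$, or $G$ is a fiber sheaf with $\ell_k(G) > 0$.
\item $G \in \CF^{(k)}$ if and only if $\kappa_k \leq 0$ on all subsheaves and $\ell_k \leq 0$ on all fiber subsheaves of $G$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By \eqref{eq:Tk}, $\kappa_k(G) \geq 0$. If equality holds, then $T^{-k}G$ has dimension at most one, so $\rho(G) \leq 0$. This forces $r(G) = \rho(G) = 0$. Thus $G$ is a fiber sheaf, and $\ell_k(G) \geq 0$ by \eqref{eq:Tk}. If $\ell_k(G)=0$, then $T^{-k}G$ has dimension zero. So $\chi(G) > 0$ and $d(G) < 0$, which is absurd.

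(2) The conditions are necessary by \eqref{eq:Tk}, since $\CF^{(k)}$ is closed under subsheaves. By (1) they exclude non-zero subsheaves in $\CT^{(k)}$.
\end{proof}

Call a line bundle $L$ with $L\cdot F=0$ \emph{balanced} if $\rho(L) \leq \rho(L(D))$ for all vertical divisors $D$. Twisting by a pullback from $S$ does not change $\rho(L)$. So by \eqref{eq:hodge}, every such $L$ has a balanced twist $L(-D)$ with $D$ vertical and effective.

\begin{lemma} \label{lem:bal}
Let $L$ be balanced and $s \geq 0$. Then $\ell_s(L\otimes I_Z)$ is bounded above as $Z$ ranges over the subschemes supported on finitely many fibers.
\end{lemma}
\begin{proof}
Choose an integer $k > s$, and let $G$ be the maximal quotient of $L$ in $\CF^{(k)}$. It is vertical, and $\rho(G) \leq 0$ by \eqref{eq:rho} because $L$ is balanced. Since $\kappa_k(G) \leq 0$, it is a fiber sheaf.

Now $L|_Z$ is an extension of a quotient of $G$ by a fiber sheaf in $\CT^{(k)}$. Lemma~\ref{lem:tilt} gives $\ell_k(L|_Z) \geq -h^1(G)$. The same bound holds for $\ell_s(L|_Z)$, because $\ell_s$ is a convex combination of $\ell_k$ and $d$.
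\end{proof}

\section{$\CF$-pairs and wall-crossing} \label{sec:pairs}
\subsection{$\CF$-pairs}
For a pure vertical sheaf $G$ of dimension two put
\[ \mu(G) = -\rho(G)/r(G), \qquad \nu(G) = d(G)/r(G). \]
The number $\mu$ is the slope along the fibers, and $\mu(G) = -1/s$ means $\kappa_s(G) = 0$. Twisting by $A$ preserves $\mu$ and raises $\nu$ by one. We consider the following classes of sheaves, each of which contains $0$.
\begin{itemize}
\item For rational $s \in (0,1]$ and $k \in \BZ\cup\{\pm\infty\}$, the class $\CF_{s,k}$ consists of the pure vertical sheaves of dimension two whose non-zero subsheaves satisfy $(\mu,\nu) \leq (-1/s,k)$ lexicographically.
\item We put $\CF_s = \CF_{s,\infty}$ and $\CF_0 = \{0\}$.
\item The class $\CF^T$ consists of the vertical sheaves in $\CF^{(1)}$.
\end{itemize}
We call these classes, and their twists by line bundles from $S$, \emph{admissible}. They are closed under subsheaves and extensions. By Lemma~\ref{lem:tilt} they are all contained in $\CF^T$, on which $\rho \geq r \geq 0$.

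\begin{defn}
An \emph{$\CF$-pair} is a sheaf $I \in {}^\perp\CF$ of rank one with $c_1(I) \in \Lambda$ whose torsion subsheaf lies in $\CF$. We write $\CP(\CF)$ for the set of $\CF$-pairs. For $\CF \subset \CF'$ we put $\CW(\CF,\CF') = \CF'\cap{}^\perp\CF$.
\end{defn}

The $\CF_0$-pairs are the sheaves $L\otimes I_Z$ with $L\cdot F=0$ and $\dim Z \leq 1$. Every $\CF$-pair is simple, since an endomorphism differs from a scalar by a map to the torsion subsheaf. By \eqref{eq:rho}, a rank one sheaf with $c_1 \in \Lambda$ and torsion in $\CF^T$ has $\rho \geq 0$.

Let $E$ be such a sheaf, or a vertical sheaf. Then $E$ has a maximal quotient in any admissible $\CF$, with kernel in ${}^\perp\CF$. For $\CF^T$ this follows from the torsion pair. In the other cases $r$ is bounded on the quotients of $E$ in $\CF$, by $\rho(E)$ in rank one and by $r(E)$ in rank zero. By purity, a quotient with largest $r$ is maximal.

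\begin{lemma} \label{lem:dec}
Let $\CF \subset \CF'$ be admissible and $\CW = \CW(\CF,\CF')$. Let $\CE$ be the set of rank one sheaves in ${}^\perp\CF$ with $c_1 \in \Lambda$ and torsion in $\CF'$. Each of the following conditions is equivalent to $E \in \CE$.
\begin{enumerate}
\item There is an exact sequence $0 \to W \to E \to I \to 0$ with $W \in \CW$ and $I \in \CP(\CF)$.
\item There is an exact sequence $0 \to I' \to E \to W' \to 0$ with $I' \in \CP(\CF')$ and $W' \in \CW$.
\end{enumerate}
Both sequences are unique.
\end{lemma}
\begin{proof}
Given $E \in \CE$, let $W$ be the kernel of the maximal $\CF$-quotient of its torsion subsheaf, and let $W'$ be the maximal $\CF'$-quotient of $E$. The converse holds because $\CF'$ is closed under subsheaves and extensions, and ${}^\perp\CF$ is closed under extensions. Uniqueness follows from $\Hom(\CW,\CP(\CF)) = 0$ and $\Hom(\CP(\CF'),\CW) = 0$.
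\end{proof}

\begin{prop} \label{prop:T}
The functor $T$ maps $\CP(\CF_0)$ bijectively onto $\CP(\CF^T)$.
\end{prop}
\begin{proof}
Let $I \in \CP(\CF_0)$. On the generic fiber $TI$ is a line bundle of degree zero. So the subobject $h^{-1}(TI)[1]$ of $TI$ in the heart $T\Coh(X)$ corresponds to a vertical subsheaf of $I$, and hence is zero. Thus $TI$ is a sheaf in $\CT^{(1)}$ with vertical torsion. For vertical $G \in \CT^{(1)}$ we have $\Hom(G,TI) = \Hom(T^{-1}G,I) = 0$. So the torsion of $TI$ lies in $\CF^T$.

Conversely let $J \in \CP(\CF^T)$. Its maximal quotient in $\CF^{(1)}$ is vertical, hence zero. So $I = T^{-1}J$ is a sheaf, and its torsion subsheaf $G$ is vertical. As a subobject of the sheaf $J$ in $T\Coh(X)$, the object $TG$ is a sheaf in $\CT^{(1)}$. The map $TG \to J$ factors through the torsion of $J$, which lies in $\CF^{(1)}$. So this map is zero, and $G = 0$.
\end{proof}

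\subsection{Wall-crossing}
Fix an integer $\rho_0 \geq 1$. From now on we only count sheaves with $\rho \leq \rho_0$, and all sets $\CP(\CF)$ and $\CW(\CF,\CF')$ are truncated accordingly. This is compatible with Lemma~\ref{lem:dec}, since $\rho \geq 0$ on all sheaves there.

\begin{defn}
Let $s>0$. A set of sheaves is \emph{$s$-bounded} if, for every $c$, its members with given $c_1$ and with $\ell_s \geq -c$ form a bounded family.
\end{defn}

If $\CP(\CF)$ is $s$-bounded and constructible, put
\[ \sP(\CF) = \sum_v \sP_v(\CF)\, y^v . \]
Here $\sP_v(\CF)$ is the Behrend weighted Euler characteristic of the set of $\CF$-pairs of class $v$ in the moduli space of simple sheaves. For a vertical class $w$ define
\[ D_w\, y^v = (-1)^{\chi(w,v)}\chi(w,v)\, y^{v+w}, \qquad E_w\, y^v = (-1)^{\chi(w,v)}\, y^{v+w}, \]
where $\chi(w,v)$ is the Euler form and terms with $\rho > \rho_0$ are set to zero.

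\begin{prop} \label{prop:wc}
Let $\CF \subset \CF'$ be admissible. Assume that $\CW = \CW(\CF,\CF')$ is open and $s$-bounded, and that $\ell_s<0$ on its non-zero objects with $\rho = 0$. Then $\CW$ determines an operator
\[ \sN(\CF,\CF') = \sum_w N_w D_w, \qquad N_w \in \BQ, \]
where $w$ runs over the classes of non-zero objects of $\CW$, with the following properties.
\begin{enumerate}
\item $\CP(\CF)$ is $s$-bounded if and only if $\CP(\CF')$ is.
\item If $\CP(\CF)$ is $s$-bounded and constructible, then so is $\CP(\CF')$, and
\[ \sP(\CF') = \exp\big(\sN(\CF,\CF')\big)\, \sP(\CF). \]
\item If $\CF \subset \CF' \subset \CF''$, the three operators are defined, and the Euler form vanishes on $\CW(\CF,\CF'')$, then $\sN(\CF,\CF'') = \sN(\CF,\CF') + \sN(\CF',\CF'')$.
\end{enumerate}
\end{prop}
\begin{proof}
Objects of $\CW$ have $r \leq \rho_0$, so they have finitely many first Chern classes. By Lemma~\ref{lem:dec}, if one of the two sets of pairs is $s$-bounded, then so is $\CE$, which contains both. This proves (1).

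In (2), the set $\CE$ is constructible by Chevalley's theorem. So is $\CP(\CF')$, because it is obtained from $\CE$ by removing the extensions of non-zero objects of $\CW$ by objects of $\CE$. We work in the motivic Hall algebra of $\Coh(X)$ \cite{Br2}, allowing infinite sums with $s$-bounded support. Lemma~\ref{lem:dec} gives
\begin{equation} \label{eq:hall}
1_{\CW} * 1_{\CP(\CF)} = 1_{\CP(\CF')} * 1_{\CW}.
\end{equation}

We use two results of Joyce and Joyce--Song. The first is the no-poles theorem. Suppose an open substack $\CW$ is of finite type in each class and is closed under extensions and direct summands. Suppose also that each class has only finitely many decompositions into classes of non-zero objects of $\CW$. Then $\eta = (\BL-1)\log 1_{\CW}$ is a regular element. See \cite[Thm~8.7]{Jo} and \cite[Thm~6.3]{Br1}, and \cite[Thms~4, 5]{BR} and \cite{BCR} for this generality. Our assumptions imply these conditions.

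The second result says that regular elements modulo $\BL-1$ form a Poisson algebra, with bracket $[\,\cdot\,,\cdot\,]/(\BL-1)$, and that Behrend weighted integration takes this bracket to $\{y^w,y^v\} = D_w y^v$, up to a universal sign. See \cite{JS} and \cite[Sec.~5]{Br2}.

Pairs are simple and of rank one, so $(\BL-1)1_{\CP(\CF)}$ is regular. Its integral is $\sP(\CF)$, again up to a universal sign. By \eqref{eq:hall} we have $1_{\CP(\CF')} = \exp(\{\eta,-\})\,1_{\CP(\CF)}$. Integrating gives (2), where the $N_w$ are the coefficients of the integral of $\pm\eta$.

For (3), taking maximal $\CF'$-quotients gives
\[ 1_{\CW(\CF,\CF'')} = 1_{\CW(\CF',\CF'')} * 1_{\CW(\CF,\CF')}. \]
Apply the Baker--Campbell--Hausdorff formula. All brackets in it integrate to zero.
\end{proof}

\section{Boundedness} \label{sec:bound}
\subsection{A Bogomolov inequality}
A pure vertical sheaf of dimension two is \emph{$\mu$-semistable} if no non-zero subsheaf has larger $\mu$.

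\begin{prop} \label{prop:bog}
Fix $\mu_0 \in \BQ$ and $r_0>0$, and consider the $\mu$-semistable sheaves $G$ with $\mu(G) = \mu_0$ and $r(G) \leq r_0$.
\begin{enumerate}
\item The number $\chi(G) - \mu_0\, d(G)$ is bounded above.
\item Fix $c'$. Those $G$ which satisfy $\chi(G) - \mu_0\, d(G) \geq -c'$, $d(G) \geq -c'$, and $d(G') \leq c'$ for all saturated subsheaves $G' \subseteq G$ of slope $\mu_0$, form a bounded family.
\end{enumerate}
\end{prop}
\begin{proof}
\textbf{Step 1.} We construct a filtration of $G$ with factors $G_1,\dots,G_l$, listed from subsheaf to quotient. Each $G_i$ will be a torsion free, $h$-slope semistable sheaf on an integral surface, and we will have
\begin{equation} \label{eq:almost}
\nu(G_{i+1}) \leq \nu(G_i) + c_0
\end{equation}
with $c_0$ depending only on $r_0$.

Start with the Harder--Narasimhan filtration for $\nu$, and let $V$ be one of its factors. Let $D_1 + \dots + D_n$ be the cycle of $V$, where the $D_j$ are prime divisors with equations $f_j$. By purity $f_1\cdots f_n$ kills $V$. Let $K_j \subset V$ be the kernel of $f_1\cdots f_j$. Then $K_j/K_{j-1}$ is an $\CO_{D_j}$-module which embeds in $V(D_1+\dots+D_{j-1})$. So its subsheaves have $\nu \leq \nu(V)+c$.

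Refine each $K_j/K_{j-1}$ by its Harder--Narasimhan filtration for $\nu$. On an integral surface $\nu$ is proportional to the usual slope. All resulting factors of $V$ have $\nu \leq \nu(V)+c$, and the $r$-weighted average of their slopes is $\nu(V)$. The weights lie in $[1/N,r_0]$. So all these slopes are within a bounded distance of $\nu(V)$, which gives \eqref{eq:almost}.

\smallskip\noindent
\textbf{Step 2.} Write $r_i,\mu_i,\nu_i,d_i$ for the invariants of $G_i$. The class $D = c_1(G_i)$ lies in a finite set. For every line bundle $L$ the sheaf $G_i\otimes L$ is slope semistable, and so is its dual $\mathcal{E}xt^1(G_i\otimes L,\CO_X)$. If $|d(G_i\otimes L)|$ is bounded, the Le Potier--Simpson estimate \cite[Thm~3.3.1]{HL} bounds $h^0$ of both sheaves. By Serre duality it then bounds
\begin{equation} \label{eq:chiL}
\chi(G_i\otimes L) = \chi(G_i) + L\cdot\ch_2(G_i) + \tfrac12 L^2\cdot D
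\end{equation}
from above. Such $L$ exist, for instance among the multiples of $A$.

If $L'\cdot D = 0$ in $N_1(X)$, adding multiples of $L'$ to $L$ does not change $d(G_i\otimes L)$. So the bound forces $L'\cdot\ch_2(G_i) = 0$. Hence $\ch_2(G_i) = B\cdot D$ for some $B \in N^1(X)_{\BQ}$. Taking $L$ within a bounded distance of $-B$ in \eqref{eq:chiL}, we find
\[ \chi(G_i) \leq \tfrac12 B^2\cdot D + c. \]

For the form $(L,L') \mapsto L\cdot L'\cdot D$, the classes $h$ and $A$ span a hyperbolic plane in which $A$ is isotropic. Write $B = \mu_i h + \alpha A + B_i$ with $B_i$ orthogonal to this plane. By the Hodge index theorem, $|B_i|^2 := -B_i^2\cdot D$ is a positive semidefinite form on the orthogonal complement. With $a_i = h^2\cdot D>0$ we have $d_i = \mu_i a_i + \alpha r_i$, and therefore
\begin{equation} \label{eq:factor}
\chi(G_i) \leq \mu_i d_i - \tfrac12 a_i\mu_i^2 - \tfrac12|B_i|^2 + c.
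\end{equation}

\smallskip\noindent
\textbf{Step 3.} Put $u_j = \sum_{i \leq j}(\mu_0-\mu_i)r_i$. Semistability gives $u_j \geq 0$, and $u_l = 0$. Summation by parts gives
\[ \sum_i (\mu_i-\mu_0)d_i = c_0\sum_{j<l} u_j - \sum_{j<l} u_j(\nu_j-\nu_{j+1}+c_0). \]
The first sum on the right grows at most linearly in the $\mu_i$, so half of the quadratic terms in \eqref{eq:factor} absorb it. Thus
\begin{equation} \label{eq:bog}
\chi(G) - \mu_0 d(G) \leq c - \sum_{j<l} u_j(\nu_j-\nu_{j+1}+c_0) - \sum_i \big(\tfrac14 a_i\mu_i^2 + \tfrac12|B_i|^2\big).
\end{equation}
By \eqref{eq:almost} every summand is non-negative. This proves (1).

In the situation of (2) every summand in \eqref{eq:bog} is bounded. The $u_j$ lie in a fixed discrete subgroup of $\BQ$. So $\nu_j-\nu_{j+1}$ is bounded whenever $u_j \neq 0$. Let $j$ be the first index with $u_j = 0$. Then $\nu_1,\dots,\nu_j$ have bounded differences, and $d_1+\dots+d_j \leq c'$ by hypothesis. So $\nu_1$ is bounded above, and by \eqref{eq:almost} so is every $\nu_i$. Since $d(G) \geq -c'$, all $\nu_i$ are bounded.

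Together with the bounds on $\mu_i$ and $|B_i|$ this bounds $\ch_2(G_i)$. The numbers $\chi(G_i)$ are bounded above by \eqref{eq:factor}, and their sum is bounded below. So the slope semistable sheaves $G_i$ have finitely many classes, and they form a bounded family \cite[Thm~3.3.7]{HL}.
\end{proof}

\subsection{Sheaves on a wall}
\begin{lemma} \label{lem:open}
Pure vertical sheaves of dimension two have Harder--Narasimhan filtrations for $\mu$ and for $(\mu,\nu)$. On such sheaves, the conditions of lying in $\CF_{s,k}$ and of lying in ${}^\perp\CF_{s,k}$ are open.
\end{lemma}
\begin{proof}
Let $E$ vary in a bounded family. After a fixed twist by a multiple of $h$, every quotient of $E$ is globally generated. It is then an iterated extension of sheaves $\CO_Y$, and $\rho(\CO_Y) \leq 0$ by \eqref{eq:rho}. So $\mu$ is bounded below on pure quotients, and hence bounded above on subsheaves. The function $d$ is also bounded above on subsheaves. Since $r$ takes finitely many values, the filtrations exist.

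Let $E_1 \subset \dots \subset E_l = E$ be the filtration for $\mu$. Its slopes $\mu_1>\dots>\mu_l$ lie in a finite set, and Proposition~\ref{prop:bog}(1) gives
\[ \chi(E) \leq c + \mu_l\, d(E) + \sum_{j<l}(\mu_j-\mu_{j+1})\, d(E_j). \]
So every $d(E_j)$ is bounded below. By Grothendieck's lemma \cite[Lem.~1.7.9]{HL} the $E_j$ form a bounded family. The same lemma then bounds the refinement by $\nu$.

Both conditions can therefore be tested on finitely many relative Quot schemes. These are proper, and a destabilizing subsheaf or quotient specializes to one, after removing its torsion of dimension at most one.
\end{proof}

For fixed $s$ write $\CW_{(j,k]} = \CW(\CF_{s,j},\CF_{s,k})$. Its objects are the $\mu$-semistable sheaves of slope $-1/s$ whose Harder--Narasimhan factors for $(\mu,\nu)$ have $j<\nu \leq k$. It is open by Lemma~\ref{lem:open}.

\begin{lemma} \label{lem:wall}
Let $k \in \BZ$. The set $\CW_{(-\infty,k]}$ is $s'$-bounded for $0<s'<s$, and $\CW_{(k,\infty]}$ is $s'$-bounded for $s'>s$. The supremum of $\ell_{s'}$ on their non-zero objects tends to $-\infty$ as $k \to -\infty$ and $k \to \infty$ respectively.
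\end{lemma}
\begin{proof}
We have $\ell_{s'} = \frac{s'}{s}\ell_s + (1-\frac{s'}{s})d$. The first term is bounded above by Proposition~\ref{prop:bog}(1). In both cases the second term is at most $(1-\frac{s'}{s})kr$. This proves the last claim, and it shows that a lower bound on $\ell_{s'}$ bounds $\ell_s$ and $d$.

Let $G' \subset G$ be saturated of slope $-1/s$. In the first case $d(G') \leq kr(G')$, and in the second $d(G/G') \geq kr(G/G')$. So Proposition~\ref{prop:bog}(2) applies.
\end{proof}

\subsection{Pairs}
We call the quotients $r/\rho$, with $0<r \in \frac1N\BZ$ and $\rho \in \{1,\dots,\rho_0\}$, the \emph{walls}. List them as $s_1<s_2<\cdots$ and put $s_0 = 0$. The number $1$ is a wall. For $s_i \leq 1$ let $\CP_i = \CP(\CF_{s_i})$. No Harder--Narasimhan factor with $\rho\leq\rho_0$ has $r/\rho$ strictly between $s_{i-1}$ and $s_i$. So Lemma~\ref{lem:dec} gives
\begin{equation} \label{eq:chamber}
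\CP_{i-1} = \CP(\CF_{s_i,-\infty}).
\end{equation}

\begin{prop} \label{prop:pairs}
For fixed $c_1$, the function $\ell_s$ is bounded above on $\CP_i$ if $s_i \leq s \leq s_{i+1}$. If $s_i<s<s_{i+1}$, then $\CP_i$ is $s$-bounded.
\end{prop}
\begin{proof}
We use induction on $i$, for all $c_1$ simultaneously.

\smallskip\noindent
\textbf{Step 1.} The function $\ell_{s_i}$ is bounded above. For $i=0$ this is the inequality $d(L\otimes I_Z) \leq d(L)$. For $i>0$, Lemma~\ref{lem:dec} and \eqref{eq:chamber} write $I \in \CP_i$ as an extension of an object of $\CP_{i-1}$ by a $\mu$-semistable sheaf of slope $-1/s_i$. Apply the induction hypothesis and Proposition~\ref{prop:bog}(1).

\smallskip\noindent
\textbf{Step 2.} We filter $I \in \CP_i$. Let $G$ be its torsion subsheaf and write $I/G = L_1\otimes I_Z$. We have $r(G) \leq \rho_0$ and $A\cdot Z \leq \rho_0$, so $L_1$ lies in a finite set. There is an effective Cartier divisor $C \subset S$ of bounded degree whose equation kills $G$, and kills $\CO_Z$ away from finitely many fibers. Multiplication by this equation embeds $(I/G)(-\pi^*C)$ in $I$. Hence $I$ contains a sheaf $L_2\otimes I_{Z_2}$, where $Z_2$ is supported on fibers and $L_2 = L_1(-2\pi^*C-D)$ is balanced and lies in a finite set.

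By \eqref{eq:rho}, every subsheaf of $I$ which contains $L_2\otimes I_{Z_2}$ has $\rho \geq \rho(L_2)$. Let $I_0$ be maximal among those for which equality holds. Then $I_0 = L_3\otimes I_{Z_3}$, where again $Z_3$ is supported on fibers and $L_3$ is balanced and lies in a finite set. Moreover $I_0 \in \CP_i$, since the kernel of a non-zero map from $I_0$ to an object of $\CF_{s_i}$ would have $\rho<\rho(L_3)$.

By maximality, all non-zero subsheaves of $I/I_0$ have $\rho>0$. So $I/I_0$ is zero or pure of dimension two, and $r(I/I_0)$ is bounded. Its Harder--Narasimhan filtration for $\mu$ gives
\[ I_0 \subset I_1 \subset \dots \subset I_l = I, \qquad G_j = I_j/I_{j-1}, \qquad 0<\rho(G_j) \leq \rho_0. \]
The numbers $\tau_j = r(G_j)/\rho(G_j)$ are walls, lie in a finite set, and decrease strictly. Since $G_l \notin \CF_{s_i}$, all of them are at least $s_{i+1}$. Thus $G_j \in {}^\perp\CF_{s_i}$, and so $I_j \in \CP_i$ with $c_1(I_j)$ in a finite set.

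Put $G_0 = I_0$, and fix $\tau_0$ larger than $s_{i+1}$ and than all possible $\tau_1$. By Lemma~\ref{lem:bal}, Proposition~\ref{prop:bog}(1) and Step~1,
\begin{equation} \label{eq:two}
\ell_{\tau_j}(G_j) \leq c, \qquad \ell_{s_i}(I_j) \leq c \qquad (0 \leq j \leq l).
\end{equation}

\smallskip\noindent
\textbf{Step 3.} For $s_i<s \leq s_{i+1}$ put $\alpha_j = (\tau_j-s)/(\tau_j-s_i)$ and $\alpha_{l+1} = 0$. Then $1>\alpha_0>\dots>\alpha_l \geq 0$ and $\ell_s = (1-\alpha_j)\ell_{\tau_j} + \alpha_j\ell_{s_i}$. Therefore
\[ \ell_s(I) = \sum_{j=0}^{l}(1-\alpha_j)\,\ell_{\tau_j}(G_j) + \sum_{j=0}^{l}(\alpha_j-\alpha_{j+1})\,\ell_{s_i}(I_j), \]
which is bounded above by \eqref{eq:two}.

Now let $s<s_{i+1}$ and $\ell_s(I) \geq -c$. All coefficients in the last formula are then positive and lie in a finite set. So all quantities in \eqref{eq:two} are bounded, and hence so are $d(G_j)$ and $\chi(G_j)$. In particular the sheaves $I_0$ form a bounded family.

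Let $j \geq 1$, and let $G' \subset G_j$ be saturated with the same slope $\mu$. Its preimage in $I_j$ lies in $\CP_i$, so $\ell_{s_i}(G') \leq c$ by Step~1. Proposition~\ref{prop:bog}(1) for $G_j/G'$ gives $\ell_{\tau_j}(G') \geq -c$. Hence
\[ (\tau_j-s_i)\,d(G') = \tau_j\,\ell_{s_i}(G') - s_i\,\ell_{\tau_j}(G') \leq c. \]
By Proposition~\ref{prop:bog}(2) the $G_j$ form a bounded family, and therefore so do the sheaves $I$.
\end{proof}

\section{Proof of the transformation law} \label{sec:proofs}
\subsection{Crossing one wall}
Let $K$ be the group of classes $(0,0,\beta,n)$ with $(n,\beta) \in \Gamma_0$. Twisting a vertical class $w$ by $kA$ gives $w + kg_w$, where
\[ g_w = \big(0,\ 0,\ c_1(w)\cdot A,\ -\rho(w)\big) \in 2K. \]

\begin{prop} \label{prop:reexp}
Let $s = s_i \leq 1$ be a wall. Then $\CP_i$ is constructible. In the terms with any fixed $c_1$ we have
\[ B\cdot\sP(\CF_{s_{i-1}}) = B\cdot\sP(\CF_{s_i}) \]
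for a finite product $B = \prod_j (1-y^{g_j})$, in which each $g_j$ is a non-empty sum of classes $g_w$ with $\rho(w)>0$.
\end{prop}
\begin{proof}
The set $\CP_0$ is open, so by induction we may assume that $\CP_{i-1}$ is constructible. Choose $s_{i-1}<s_-<s<s_+<s_{i+1}$. We apply Proposition~\ref{prop:wc} to $\CF_{s,-\infty} \subset \CF_{s,k}$ at $s_-$, and then to $\CF_{s,k} \subset \CF_{s,\infty}$ at $s_+$. Its hypotheses hold by Lemma~\ref{lem:wall} and Proposition~\ref{prop:pairs}. We find that $\CP(\CF_{s,k})$ is constructible and both $s_-$- and $s_+$-bounded, and that $\CP_i$ is constructible.

Put $U_k = \sP(\CF_{s,k})$. By the last claim of Lemma~\ref{lem:wall}, we have coefficient by coefficient
\begin{equation} \label{eq:limits}
\lim_{k \to -\infty} U_k = \sP(\CF_{s_{i-1}}), \qquad \lim_{k \to \infty} U_k = \sP(\CF_{s_i}).
\end{equation}
Write $\sN(\CF_{s,0},\CF_{s,1}) = \sum N_wD_w$. Twisting by $kA$ identifies $\CW_{(0,1]}$ with $\CW_{(k,k+1]}$. So $U_{k+1} = \exp(\sN_k)U_k$, where
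\begin{equation} \label{eq:Nk}
\sN_k\, y^v = \sum_w N_w D_{w+kg_w}\, y^v = \sum_w N_w\, y^{kg_w}\big(D_w + k\,\chi(g_w,v)E_w\big)y^v .
\end{equation}
Here $g_w$ takes finitely many values, $\chi(g_w,v)$ depends on $v$ only through $c_1(v)$, and every term raises $\rho$.

Let $\mathsf{S}$ be the shift $k \mapsto k+1$ on sequences. We claim that each component of the sequence $(U_k)$ with fixed $c_1$ and $\rho$ is killed by an operator
\begin{equation} \label{eq:rec}
(\mathsf{S}-1)\prod_j(\mathsf{S}-y^{g_j}),
\end{equation}
with $g_j$ as in the statement and repetitions allowed.

Suppose a sequence $V$ is killed by a product $P$ of operators $\mathsf{S}-y^g$ with $g \in 2K$. For $g \in 2K$ we have $[D_w,y^g] = \chi(w,g)y^gE_w$ and $[E_w,y^g] = 0$. Let $D$ be multiplication by $k$, or one of the sums of operators $N_wD_w$ or $N_wE_w$ in \eqref{eq:Nk}. Then $[P,[P,D]] = 0$, so $P^2$ kills $DV$. Also, $y^{kg_w}V$ is killed by the operator obtained from $P$ by multiplying all its roots by $y^{g_w}$.

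A component of $(\mathsf{S}-1)U = (\exp(\sN_k)-1)U$ is a finite sum of sequences obtained by these operations from components with smaller $\rho$. Each of them involves at least one factor $y^{kg_w}$. The claim follows by induction on $\rho$.

By \eqref{eq:rec}, applying $\prod_j(\mathsf{S}-y^{g_j})$ to the component gives a constant sequence. Now compare its two limits using \eqref{eq:limits}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Let $L$ be zero or a member of a fixed basis of $\Lambda$. Choose $\rho_0 \geq \rho(L) + A\cdot H$ for all these $L$. Choose an irrational $\varepsilon>0$ such that $h+\varepsilon L$ is ample and the intervals $(0,\varepsilon]$ and $(1,1+\varepsilon]$ contain no wall. Put
\[ \xi = (\varepsilon,\ h+\varepsilon L), \qquad \lambda = (1,L). \]
Note that $\sigma_{-\lambda}$ is a ring isomorphism $R_\xi \to R_{\xi+\lambda}$. We identify $y^{v_L(n,\beta)}$ with $q^nQ^\beta$. Since
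\[ \ell_s(v_L(n,\beta)) = \ell_s(L) - sn - (h+sL)\cdot\beta, \]
an $s$-bounded set of pairs gives a series in $R_{(s,h+sL)}$.

\smallskip\noindent
\textbf{Step 1.} The part of $\sP(\CF_0)$ with classes in $v_L(\Gamma_H)$ is $\DT_H$ times the number of numerically trivial line bundles. Let $\sM_H$ be the corresponding part of $\sP(\CF_1)$, divided by the same number. By Proposition~\ref{prop:pairs} we have $\DT_H \in R_\xi$ and $\sM_H \in R_{\xi+\lambda}$. By Lemma~\ref{lem:unit} and the ampleness of $h+\varepsilon L$, the series $\DT_0$ is a unit in $R_\xi$. So $\sZ_H \in R_\xi$.

Proposition~\ref{prop:reexp} for the walls in $(0,1]$ gives
\begin{equation} \label{eq:B}
B\cdot\DT_H = B\cdot\sM_H, \qquad B\cdot\DT_0 = B\cdot\sM_0,
\end{equation}
where $B$ is a product of binomials $1-y^g$. Each $g = (0,0,\beta,n) \in K$ has $n<0$, and $y^g$ acts as the monomial $z = q^{L\cdot\beta-n}Q^{-\beta}$. The exponent of $z$ is not proportional to $(0,F)$. Since $1-z$ divides $\phi(z)$, the polynomial $B$ divides a theta product $\Theta_B$ in the ring of entire series.

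\smallskip\noindent
\textbf{Step 2.} By Lemma~\ref{lem:tilt}, $\CW(\CF_1,\CF^T)$ consists of the fiber sheaves all of whose subsheaves have $\chi \leq -d$. This condition is open. For $s>1$ these sheaves satisfy $\ell_s \leq -(s-1)d$, so they form an $s$-bounded set. Hence Proposition~\ref{prop:wc} applies at $s = 1+\varepsilon$.

For $w \in K$ the number $\chi(w,v_L(n,\beta))$ does not depend on $(n,\beta)$. So on the terms with $c_1=L$, passing from $\sP(\CF_1)$ to $\sP(\CF^T)$ is multiplication by a unit $f \in R_{\xi+\lambda}$ supported on $\Gamma_0$.

We can also compute $\sP(\CF^T)$ by Proposition~\ref{prop:T} and Lemma~\ref{lem:num}. Twisting by $\pi^*M$ preserves $\CF^T$. The equivalences induce local isomorphisms of the moduli space of simple sheaves, so they preserve the Behrend function. Thus
\[ f\cdot\sM_H = c_L\, j_H(-\lambda)^{-1}\,\sigma_{-\lambda}\DT_H . \]
Dividing by the same identity for $H=0$, we obtain
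\[ \sM_H = \sM_0\cdot\sZ_H', \qquad \text{where}\quad \sZ_H' = j_H(-\lambda)^{-1}\sigma_{-\lambda}\sZ_H \in R_{\xi+\lambda}. \]
By \eqref{eq:B} the series $B\cdot\DT_0$ lies in $R_\xi\cap R_{\xi+\lambda}$, and
\begin{equation} \label{eq:key}
(B\cdot\DT_0)\cdot\sZ_H = (B\cdot\DT_0)\cdot\sZ_H' .
\end{equation}

\smallskip\noindent
\textbf{Step 3.} Let $\Theta \neq 0$ be an entire series supported on $\Gamma_0$ which every $\sigma_{k,L}$ multiplies by a monomial. Call $\Theta$ \emph{good for} $\lambda' \in \BZ\oplus\Lambda$ if
\[ \sigma_{\lambda'}(\Theta\sZ_H) = \frac{\sigma_{\lambda'}\Theta}{\Theta}\cdot j_H(\lambda')\cdot\Theta\sZ_H \]
as formal series. These $\lambda'$ form a subgroup, which can only grow if $\Theta$ is multiplied by another such series. If $\Theta$ is good for $\lambda'$, then $\Theta\sZ_H$ lies in $R_{\xi+\lambda'}$. Being good for $\lambda$ is equivalent to $\Theta\sZ_H = \Theta\sZ_H'$.

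First let $L=0$. By Lemma~\ref{lem:unit}, $\DT_0$ is a unit in $R_\xi\cap R_{\xi+\lambda}$. So \eqref{eq:key} gives $B\sZ_H = B\sZ_H'$. Hence every $\Theta$ divisible by this $B$ is good for $(1,0)$. Fix such a theta product $\Theta$.

Now let $L$ be a basis element. For all $k \in \BZ$ we have
\[ \Theta\sZ_H \in R_{\xi+(k,0)}, \qquad \Theta\sZ_H' \in R_{\xi+\lambda+(k,0)}. \]
For $k \gg 0$, Lemma~\ref{lem:unit} shows that $\DT_0$ is a unit in the intersection of these two rings. So we may multiply \eqref{eq:key} by $\Theta$ and then cancel $\DT_0$. This gives $B\Theta\sZ_H = B\Theta\sZ_H'$. Therefore $\Theta_B\Theta$ is good for $(1,L)$.

The product $\Theta_H$ of these finitely many theta products is good for all of $\BZ\oplus\Lambda$. The set of $\xi'$ with $\Theta_H\sZ_H \in R_{\xi'}$ is convex and contains a translate of $\BZ\oplus\Lambda$. So it contains all $(s,\omega)$ with $\omega\cdot F = 1$, and $\Theta_H\sZ_H$ is entire. \qed

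\subsection{Proof of Theorem \ref{thm:poles}}
Now every vertical divisor is a pullback. We determine the polynomial $B$ of \eqref{eq:B} for $L=0$. Let $s = s_i = a/b \leq 1$ be a wall, with $a$ and $b$ coprime.

\smallskip\noindent
\textbf{Step 1.} Let $G \in \CF_s$, let $C_j$ be the irreducible curves over which it is supported, and let $G_j$ be the largest subsheaf supported over $C_j$. The injection $\bigoplus G_j \to G$ has a fiber sheaf as cokernel. We have
\[ c_1(G_j) = a_j\pi^*C_j, \qquad \pi_*\ch_2(G_j) = c_1(\pi_*G_j) = -b_jC_j \]
for integers with $0<a_j \leq sb_j$. So $-\pi_*\ch_2(G)$ is effective. The same then holds for $-\pi_*\ch_2(I)$, if $I$ is an $\CF_{s,0}$-pair and $c_1(I)$ is a pullback.

If $\mu(G) = -1/s$, then $a_j = sb_j$ for all $j$. The class $w$ of $G$ therefore satisfies
\[ c_1(w) = a\,\pi^*C, \qquad \pi_*\ch_2(w) = -b\,C \]
for a non-zero effective class $C = C(w)$. For two such classes,
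\[ \chi(w,w') = \ch_2(w)\cdot c_1(w') - c_1(w)\cdot\ch_2(w') = 0. \]

\smallskip\noindent
\textbf{Step 2.} By Proposition~\ref{prop:wc}(3), the coefficient $N_w$ in $\sN(\CF_{s,j},\CF_{s,k})$ is independent of $j$ and $k$ as long as $j<\nu(w) \leq k$. Let $M$ be a line bundle on $S$. Twisting by $\pi^*M$ changes $\nu$ by at most a fixed integer $c$, so
\[ \CF_{s,k-c} \subset \CF_{s,k}\otimes\pi^*M \subset \CF_{s,k+c}. \]
By additivity again, for $j \ll 0 \ll k$ the coefficient $N_w$ does not change if $\CF_{s,j}$ and $\CF_{s,k}$ are replaced by their twists. Hence $N_{w\otimes\pi^*M} = N_w$. This twist adds $(M\cdot C)\,g$ to $w$, where $g = (0,0,aF,-b)$. We conclude that
\[ N_{w+\dv(C)g} = N_w . \]

\smallskip\noindent
\textbf{Step 3.} Put $u = (-1)^by^g = p^bt^{-a}$. We have $\chi(w,g) = 0$, and $\chi(g,v) = b$ for the class $v$ of a pair. So $u$ commutes with the $D_w$, and
\[ D_{w+kg} = u^k(D_w + kb\,E_w). \]
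Let $\sN_C^+$ and $\sN_C^-$ be the sums of the $N_wD_w$ with $C(w) = C$ and with $\nu(w)>0$ and $\nu(w) \leq 0$ respectively. The second difference of a linear function vanishes, so Step~2 gives
\[ (1-u^{\dv(C)})^2\,\sN_C^+ = -(1-u^{\dv(C)})^2\,\sN_C^- . \]
This operator is therefore defined on both sides of the wall. On the other hand,
\[ \sP(\CF_{s_i}) = \exp\Big(\sum_C\sN_C^+\Big)U_0, \qquad \sP(\CF_{s_{i-1}}) = \exp\Big(-\sum_C\sN_C^-\Big)U_0 . \]
The terms of these expansions indexed by $C_1,\dots,C_l$ agree after multiplication by $\prod_j(1-u^{\dv(C_j)})^2$. By Step~1 they contribute to $v_0(\Gamma_H)$ only if $H - \sum bC_j$ is effective or zero.

Let $\psi_e$ be the $e$-th cyclotomic polynomial. Since $e \mid \dv(C_j)$ is equivalent to $eb \mid \dv(bC_j)$, the identities \eqref{eq:B} for $L=0$ hold with
\[ B = \prod_{a/b}\ \prod_{e \geq 1}\psi_e(p^bt^{-a})^{2\,l_{eb}(H)}, \]
where $a/b$ runs over the walls in $(0,1]$.

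\smallskip\noindent
\textbf{Step 4.} Factor the binomials in $\phi(p^k)$ into cyclotomic polynomials. This shows that $\Psi_n$ is, up to a unit, the product of the $\psi_e((p^bt^{-a})^{\pm1})^2$ over all $a/b \in \BQ$ and $e$ with $eb = n$. The sign is chosen to make the exponent of $t$ non-negative. So $\Psi_n$ is entire, and $B$ divides $\Theta_H = \prod\Psi_e^{l_e(H)}$. By the proof of Theorem~\ref{thm:main}, $\Theta_H$ is good for $(1,0)$.

That proof also gives a theta product $\Theta'$ such that $\Theta'\Theta_H$ is good for $\BZ\oplus\Lambda$. All classes $c_1(w)\cdot A$ are now multiples of $F$, so $\Theta'$ involves only $q$ and $t$. It is fixed by $\sigma_{0,L}$ for every $L \in \Lambda$. Since $\varepsilon$ is irrational, it is a unit in $R_{(\varepsilon,h)}\cap R_{(\varepsilon,h-L)}$, and so it can be cancelled. Thus $\Theta_H$ is good for $(0,L)$ as well, and we conclude as before. \qed

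\subsection{Proof of Theorem \ref{thm:euler}}
Unweighted integration is also a Poisson map, for the bracket without the sign $(-1)^{\chi(w,v)}$ \cite[Sec.~5]{Br2}. The unweighted DT/PT correspondence is proved in \cite{T1}. So the proofs above apply once the signs in $D_w$, $E_w$ and $u$ are dropped. \qed

\section{Applications and an example} \label{sec:appl}
\subsection{Proof of Corollary \ref{cor:GW}}
Write $g = g_H$ and $\Phi = \Theta_H\sZ_H = \sum_n c_n(Q)q^n$. Since $\Phi$ is entire, the coefficient of each $Q^\beta$ is a Laurent polynomial in $q$. It is invariant under $q \mapsto q^{-1}$ by the rationality theorem for stable pairs \cite{Br1, T2}. Together with Theorem~\ref{thm:poles} this gives
\[ c_{-n} = c_n, \qquad c_{n+2g} = t^{n+g}c_n . \]
If $g<0$, this forces $\Phi = 0$, because $\Phi \in R_{(0,h)}$. If $g \geq 0$, it shows that $c_0,\dots,c_g$ determine $\Phi$.

The products $\phi_{-2,1}^i\phi_{0,1}^{g-i}$ satisfy the same relations. Modulo $t$ they form a basis of the symmetric Laurent polynomials of degree at most $g$. So the matrix of their coefficients $c_0,\dots,c_g$ is invertible over $\BQ[[t]]$, which proves the formula.

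Put $q = -e^{iu}$. Then $\phi_{-2,1} = u^2+O(u^4)$ and $\phi_{0,1} = 12+O(u^2)$, so $\Phi$ modulo $u^{2g+2}$ determines the $f_i$. By the GW/PT correspondence for Calabi--Yau threefolds \cite{Pa}, $\sZ_H$ is the part over $H$ of
\[ \exp\Big(\sum_{\pi_*\beta \neq 0}\ \sum_{g' \geq 0}\mathsf{GW}_{g',\beta}\,u^{2g'-2}Q^\beta\Big). \]
Each monomial in this part has at most $l_1(H)$ factors, and $u^{2l_1(H)}$ divides $\Theta_H$. So an invariant of genus $g'$ enters $\Phi$ only in order $u^{2g'}$ or higher. \qed

\subsection{Reduced classes} \label{sec:reduced}
In the setting of \cite{OS}, let $H$ be reduced. Then $\Theta_H$ is a power of $\phi(p)$. The relations above show that the substitution $q \mapsto t/q$ multiplies $\Phi$ by $q^{2g}t^{-g}$. The series $1/\phi(p)$ has the same expansion in all rings $R_{(s,h)}$ with $0<s<1$, and the substitution exchanges $s$ and $1-s$. Hence
\begin{equation} \label{eq:OS}
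\sZ_H(q^{-1}t,t) = q^{2m}t^{-m}\,\sZ_H(q,t)
\end{equation}
holds coefficient by coefficient. This is \cite[Thm~1]{OS}.

\subsection{A non-reduced class} \label{sec:example}
We show that \eqref{eq:OS} can fail for non-reduced $H$. Let $X$ be a general Weierstrass Calabi--Yau threefold over the Hirzebruch surface $\mathbb{F}_1$, with section $S_0$. Let $C \subset S_0$ be the $(-1)$-curve. It has normal bundle $\CO(-1)^{\oplus2}$, and it is a section of the rational elliptic surface $Y = \pi^{-1}\pi(C)$. Take $H = 2\pi_*C$, so that $m=-3$. Let $z_{n,k}$ be the coefficient of $q^nQ^{2C+kF}$ in $\sZ_H$. Then \eqref{eq:OS} would give $z_{1,1} = z_{5,-1}$.

The curve $C$ is the only curve in $Y$ of negative degree on $S_0$, and $S_0\cdot C = -1$. So $2C-F$ is not effective, and $z_{5,-1} = 0$. For the same reason, a Cohen--Macaulay curve $Z$ of class $2C+F$ is of one of two kinds. It may be a disjoint union of two sections of $Y$, and then $\chi(\CO_Z) = 2$. Otherwise it is the union of a fiber and a double structure on $C$.

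A double structure has $\chi \geq 3$ and meets a fiber in length at most two. Both bounds are attained only by the double structure contained in $Y$. So $P_1(X,2C+F)$ consists of the curves $Z$ in the pencil $|2C+F|$ on $Y$. It is smooth, because $N_{Y/X} = \omega_Y$ and $H^0(\omega_Y|_Z) \cong H^1(\CO_Y(Z))^\vee = 0$. Hence $\sP_{1,2C+F} = -2$.

Division by $\PT_0$ does not affect this coefficient, since $\sP_{n,2C} = 0$ for $n<3$. Thus $z_{1,1} = -2 \neq z_{5,-1}$. By Section~\ref{sec:reduced}, no power of $\phi(p)$ is a denominator for this class. So the factor $\Psi_2$ in Theorem~\ref{thm:poles} cannot be omitted.

\end{document}
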